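\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cV}{\mathcal V}\newcommand{\m}{\mathfrak m}
\newcommand{\hot}{\mathbin{\widehat\otimes}}\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ord}{Ord}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{length}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\WD}{WD}\DeclareMathOperator{\rec}{rec}
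\newtheorem{Lem}{Lemma}[section]\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Def}[Lem]{Definition}\newtheorem{Rem}[Lem]{Remark}
\newtheorem*{Hyp}{Hypothesis}\newtheorem*{Main}{Main Theorem}

\title[The Fontaine--Mazur conjecture over CM fields]{Completed cohomology, $p$-adic families and the Fontaine--Mazur conjecture over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a CM field in which the prime $p\geq5$ splits completely. We prove that a two-dimensional geometric $p$-adic Galois representation of $F$ with distinct Hodge--Tate weights is automorphic, provided that its reduction is automorphic, is decomposed generic and satisfies the Taylor--Wiles hypothesis. We assume no self-duality, and no relation at $p$ between the representation and the given automorphic lift of its reduction.

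This is the analogue over CM fields, imaginary quadratic fields included, of the theorem of Kisin and Emerton. The proof patches complexes over Pa\v{s}k\=unas' endomorphism algebras. It does not need the conjectural vanishing of mod $p$ cohomology outside the tempered range.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $g$ be a newform which is Steinberg at a prime $p$. Its $\mathcal L$-invariant is the one parameter of the Galois representation at $p$ that the smooth local component does not see. In \cite{GR} Gehrmann and Rosso show that $p$-adic cohomology does see it, for Hilbert modular forms and for definite unitary groups. Their tool is cohomology with values in families of principal series. Their last section explains what goes wrong for Bianchi modular forms: the cohomology is spread over several degrees, and a cusp form does not move over the whole weight space.

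Over $\Q$ the equality of $\mathcal L$-invariants belongs to the $p$-adic Langlands programme for $\GL_2(\Q_p)$. The main arithmetic application of that programme is the work of Kisin \cite{Ki2} and Emerton \cite{Em2} on the Fontaine--Mazur conjecture. Our aim is to prove their theorem over CM fields.

\begin{Main}
Let $F$ be an imaginary CM field and $p\geq5$ a prime that splits completely in $F$. Let $\rho\colon\Gal_F\to\GL_2(\overline\Q_p)$ be continuous and unramified almost everywhere. Assume:
\begin{enumerate}[(a)]
\item $\rho$ is de Rham with distinct Hodge--Tate weights at every place above $p$;
\item $\bar\rho$ is decomposed generic, and $\bar\rho(\Gal_{F(\zeta_p)})$ is absolutely irreducible (and enormous if $p=5$);
\item $\bar\rho\cong\bar\rho_\pi$ for some regular algebraic cuspidal representation $\pi$ of $\GL_2(\A_F)$.
\end{enumerate}
Then $\rho\cong\rho_{\pi'}$ for a regular algebraic cuspidal representation $\pi'$ of $\GL_2(\A_F)$.
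\end{Main}

The weights and types of $\rho$ and $\pi$ are arbitrary and unrelated, and there is no condition on $\bar\rho$ at $p$. We do not assume that the weights of $\rho$ have the symmetry that weights of cusp forms must have. This is a consequence (see Corollary \ref{symmetry}). The theorem is not the full conjecture, since it needs (b), (c) and the splitting of $p$.\\

The closest earlier lifting theorems without self-duality follow Calegari and Geraghty \cite{CG}. They require $\rho$ and $\rho_\pi$ to resemble each other at $p$: both Fontaine--Laffaille of the same weight or both ordinary \cite{ACC}, both of weight two and of matching kind \cite{CN}, or on the same component of a crystalline deformation ring \cite{BCGNT}. Gee and Newton \cite{GN} showed that many cases of the Main Theorem would follow from several conjectures, among them $p$-adic local-global compatibility and the vanishing of mod $p$ cohomology outside the tempered range. Recently Ivan\v{c}i\'c \cite{Iva} proved compatibility with the $p$-adic Langlands correspondence for the completed homology of $\GL_2$ over CM fields of degree greater than two. See also \cite{Pan} and \cite{Tho} for other progress on the conjecture.\\

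In Section \ref{Local} we recall the local theory and attach to completed cohomology a perfect complex $\cF$ over a Noetherian algebra $\cE$. Classical cohomology of any weight is a tensor product $\cF\otimes_\cE\cN$. So are Hida families, which play here the role of the big principal series of \cite{GR}. The use of Pa\v{s}k\=unas' algebra $\cE$ for the Fontaine--Mazur conjecture follows Pan \cite{Pan}.

In Section \ref{Global} we prove the two compatibility statements that we need. The first concerns the centre of $\cE$. It is a statement of the kind proved in \cite{Iva}, and we claim no novelty for it. The second concerns ordinary parts at a single place (compare \cite{Hev}). One argument gives both. It is a variant of the degree shifting of \cite{ACC} and \cite{CN}, combined with a density argument as in \cite{Em2} and \cite{Pan}.

In Section \ref{Patching} we patch the complexes $\cF$. We do not show that the result is a module. Instead we prove that its generic Euler characteristic is non-zero (Proposition \ref{seed}). This is the main new step. It starts from the idea of Khare and Thorne \cite{KT} to work at a classical point, and it leaves the weight of $\pi$ by an intersection multiplicity computation. The derived form \cite[\S6.3]{ACC} of Taylor's Ihara avoidance then gives full support. In Section \ref{Applications} we show that regular de Rham points are classical and deduce the Main Theorem.

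\subsection*{Notations}
Let $E/\Q_p$ be a finite extension with integers $\cO$, uniformizer $\varpi$ and residue field $k$. We enlarge it whenever convenient, and we fix an isomorphism $\overline\Q_p\cong\mathbb C$. Our normalizations are those of \cite{ACC}: uniformizers correspond to geometric Frobenius elements, the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$, and $\rec$ is the Tate-normalized local Langlands correspondence.

We write $V_\lambda$ for the algebraic representation of highest weight $\lambda$ and $\cV_\lambda$ for a stable lattice. A two-dimensional representation of $\Gal_{\Q_p}$ \emph{has weight} $\lambda=(\lambda_1\geq\lambda_2)$ if it is de Rham with Hodge--Tate weights $\lambda_2$ and $\lambda_1+1$. The symbol $\vee$ denotes the Pontryagin dual or, for finite-dimensional representations, the contragredient.

\subsection*{The setup}
Throughout, $F$ is an imaginary CM field in which $p\geq5$ splits completely, and $f=[F^+:\Q]$. For each of the $2f$ places $v\mid p$ we put $G_v=\GL_2(F_v)$ and $\Gal_v=\Gal_{F_v}$. We put $G_p=\prod_{v\mid p}G_v$.

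A mod $p$ representation of $\Gal_F$ is \emph{decomposed generic} if there is a prime $\ell\neq p$, totally split in $F$, such that at all places above $\ell$ it is unramified and no two Frobenius eigenvalues have ratio $\ell$. For \emph{enormous} see \cite[\S6.2]{ACC}. If $p\geq7$, every absolutely irreducible subgroup of $\GL_2(k)$ is enormous \cite[\S3.2]{GN}.

Let $X_K$ be the locally symmetric space of $\GL_2/F$ of level $K$, of dimension $4f-1$. Let $\m$ be a maximal ideal of the spherical Hecke algebra whose Galois representation $\bar\rho$ is absolutely irreducible and decomposed generic. We use the following facts.
\begin{enumerate}[(G1)]
\item The group $H^i(X_K,\cV_\lambda)_\m[1/p]$ vanishes unless $f\leq i\leq3f-1$. The eigensystems in these groups are exactly those of the cuspidal $\pi$ of weight $\lambda$ and level $K$ with $\bar\rho_\pi\cong\bar\rho$ \cite[Theorem 2.4.10]{ACC}.
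\item If $\pi$ is cuspidal of weight $\lambda$ and $v\mid p$, then $\rho_\pi|_{\Gal_v}$ has weight $\lambda_v$ and $\WD(\rho_\pi|_{\Gal_v})^{ss}\cong\rec(\pi_v)^{ss}$ (\cite[Theorem 1.1]{Hev}, \cite[Theorem 1.2.1]{AHTW}).
\item There is a lift $\rho_\m$ of $\bar\rho$ to the Hecke algebra of $R\Gamma(X_K,\cO)_\m$ with the usual characteristic polynomials of Frobenius \cite{CGH}.
\end{enumerate}
We assume the following until Section \ref{FM}, where it is removed by base change.
\begin{Hyp}[CM]
The field $F$ contains an imaginary quadratic field, and $f\geq4$.
\end{Hyp}

\section{The local theory}\label{Local}
We collect what we need about $G=\GL_2(\Q_p)$ and products of copies of it.

\subsection{Blocks}
Let $T$ be the diagonal torus and $N$ the upper unipotent subgroup of $G$. Let $\Ord$ be Emerton's functor of ordinary parts \cite{Em1} for $TN$. We identify a pair $\xi=(\xi_1,\xi_2)$ of characters of $\Gal_{\Q_p}$ with the character $\xi_1\otimes\xi_2\epsilon$ of $T$. Its continuous induction $I(\xi_1,\xi_2)$ from the lower Borel subgroup has ordinary part $\xi$. It is irreducible unless $\xi_1=\xi_2\epsilon$. In that case its constituents are $\xi_1\circ\det$ and the twist of the continuous Steinberg representation by this character. For an absolutely irreducible $r\colon\Gal_{\Q_p}\to\GL_2(E)$ let $\Pi(r)$ be Colmez's Banach representation, normalized to have central character $\epsilon\det r$.

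The blocks of the category of locally admissible smooth representations of $G$ on torsion $\cO$-modules are indexed, after extending scalars, by semisimple two-dimensional mod $p$ representations $\bar r$. Fix one. Let $J$ be the injective hull of the sum of its irreducible objects and put
$$\cP=J^\vee,\quad\cE=\End_G(\cP),\quad\cP(U,\lambda)=((J\otimes\cV_\lambda)^U)^\vee,\quad\cP^\ord=\Ord(J)^\vee$$
for $U\subseteq\GL_2(\Z_p)$ open. The last two are finitely generated left $\cE$-modules.

Let $Z$ be the pseudodeformation ring of $\bar r$, with universal trace $t$. Let $\Lambda$ be the product of the deformation rings of the ordered pairs $\bar\xi$ with $\bar\xi_1\oplus\bar\xi_2=\bar r$. It is finite over $Z$ via $t\mapsto\xi_1+\xi_2$. Since $\Ord$ is right adjoint to an exact functor, $\cP^\ord$ is a finite projective $\Lambda$-module.

\begin{Thm}[Berger, Breuil, Colmez, Emerton, Pa\v{s}k\=unas]\label{pLL}\leavevmode
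\begin{enumerate}[(i)]
\item The centre of $\cE$ is $Z$, and $\cE$ is finite over $Z$. The functor $m\mapsto(m\hot_\cE\cP)^\vee$ is an anti-equivalence from compact right $\cE$-modules to the block.
\item Let $y\colon Z\to E$ be the trace of $r$. The simple modules over $\cE\otimes_{Z,y}E$ correspond to $\Pi(r)$ if $r$ is absolutely irreducible, and to the constituents of $I(\xi_1,\xi_2)$ and $I(\xi_2,\xi_1)$ if $r^{ss}=\xi_1\oplus\xi_2$. If $m$ corresponds to $\Pi$, then $m\otimes_\cE\cP(U,\lambda)$ is dual to $(\Pi\otimes V_\lambda)^U$ and $m\otimes_\cE\cP^\ord$ is dual to $\Ord\Pi$.
\item Unless $r^{ss}$ is a twist of $1\oplus\epsilon$, the completion $\widehat\cE_y$ of $\cE[1/p]$ is Morita equivalent to that of the universal Cayley--Hamilton algebra.
\item We have $(\Pi(r)\otimes V_\lambda)^U\neq0$ for some $U$ if and only if $r$ has weight $\lambda$. For fixed $U$ only finitely many inertial types occur.
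\item Let $r$ be crystalline of weight $\lambda$ and let $\tau$ be an irreducible principal series with $\rec(\tau)=\WD(r)^{ss}$. Then the universal unitary completion of $\tau\otimes V_\lambda^\vee$ is admissible, and $t$ acts on it by $\tr r$.
\end{enumerate}
\end{Thm}
\begin{proof}
For (i)--(iii) see \cite{Pa2} and \cite[Theorems 1.1--1.4]{PT}. For (iv) see \cite{Col} and \cite{Em2}, and for (v) see \cite{BB}, \cite{BE} and \cite{Pa1}.

These references fix a central character. As $p$ is odd, the pro-$p$ part of the action of the centre has a unique square root. Twisting by it identifies our block with the category of objects of a block with fixed central character, endowed with a smooth action of $\Z_p^2$. This adds two variables to both $\cE$ and $Z$.
\end{proof}

Thus $t(\gamma)$, for $\gamma\in\Gal_{\Q_p}$, is a natural endomorphism of every locally admissible representation (extend scalars and descend if necessary). By (ii) it acts on $\cP^\ord$ as $\xi_1(\gamma)+\xi_2(\gamma)$.

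\subsection{Good points}
We call $r$ \emph{good} if it is absolutely irreducible, or a non-split extension of two characters whose ratio is not $1$ or $\epsilon^{\pm1}$. This is an open condition.

\begin{Lem}\label{order}
Let $r$ be good with trace $y$. Then $\widehat Z_y$ is the universal deformation ring of $r$, it is regular, and $\widehat\cE_y$ is free over it.
\begin{enumerate}[(i)]
\item If $r$ is irreducible, then $\widehat\cE_y$ is a matrix algebra over $\widehat Z_y$.
\item If $r$ is reducible, the reducible locus in $\widehat Z_y$ is cut out by one element $s$. The left module $\widehat\cE_y/s$ has a filtration whose graded module is a direct sum of copies of $\widehat\cP^\ord_y$.
\end{enumerate}
\end{Lem}
\begin{proof}
In both cases $r$ is unobstructed, and (i) is immediate from Theorem \ref{pLL}(iii). In case (ii) both groups $\Ext^1(\xi_i,\xi_j)$, $i\neq j$, are lines. So $\widehat Z_y$ is the deformation ring of $r$ by \cite[\S1.4]{Ki2}. It has dimension $5$, and the reducible locus is smooth of dimension $4$. The off-diagonal modules of the Cayley--Hamilton algebra are cyclic \cite[\S\S1.4--1.5]{BC}. Hence the universal deformation identifies this algebra with
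$$\begin{pmatrix}\widehat Z_y&\widehat Z_y\\ s\widehat Z_y&\widehat Z_y\end{pmatrix}.$$
Let $M_j$ be $\widehat Z_y/s$, with action through the $j$-th diagonal entry. Modulo $s$, each of the two indecomposable projective modules has a filtration with pieces $M_1$ and $M_2$.

On the other hand $\Lambda\otimes_Z\widehat Z_y=(\widehat Z_y/s)^2$, with one factor for each ordering of the characters. The two summands of $\widehat\cP^\ord_y$ are free over $\widehat Z_y/s$. By adjunction their fibres are dual to the simple modules attached to $I(\xi_1,\xi_2)$ and $I(\xi_2,\xi_1)$. So $\widehat\cP^\ord_y$ corresponds to $M_1\oplus M_2$.
\end{proof}

Let $R^\square$ be the framed deformation ring of any two-dimensional mod $p$ representation of $\Gal_{\Q_p}$. By \cite{BIP} it is $\cO$-flat of relative dimension $8$, and both $R^\square$ and $R^\square/\varpi$ are geometrically integral.

\begin{Lem}\label{dims}
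In $\Spec R^\square[1/p]$ the reducible locus has dimension at most $7$, and the locus of points that are not good has dimension at most $6$. On the irreducible locus, the preimage of the support of $\cP(U,\lambda)$ has dimension at most $5$.
\end{Lem}
\begin{proof}
Pairs of characters form a space of dimension $4$, and those with ratio $1$ or $\epsilon^{\pm1}$ form one of dimension $2$. A representation with given ordered characters is determined by a line and a cocycle. This gives $3+\dim H^2(\xi_1/\xi_2)$ parameters, which is $3$ unless $\xi_1/\xi_2=\epsilon$, and $4$ in that case. A split one is determined by two lines. This proves the first two claims. The last follows from Theorem \ref{pLL}(ii) and (iv), since the generic fibres of potentially semistable framed deformation rings have dimension $5$ by \cite{Ki1}.
\end{proof}

\subsection{Complexes}
Fix a block for each $v\mid p$. From now on $\cP$, $\cE$, $Z$ and $\cP(U,\lambda)$ denote the completed tensor products of the local objects. Theorem \ref{pLL}(i) remains true for $G_p$ (see \cite[\S3.3]{Pan} and \cite[Appendix B]{GN}).

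\begin{Pro}\label{complex}
The ring $\cE$ has finite global dimension. Let $\Delta$ be a finite abelian $p$-group. Let $C$ be a complex of smooth $G_p\times\Delta$-representations whose cohomology is bounded, admissible and in the block. Then there is a minimal complex $\cF$ of finite projective right $\cE[\Delta]$-modules, functorial up to homotopy, with $(\cF\otimes_\cE\cP)^\vee\simeq C$. Moreover:
\begin{enumerate}[(i)]
\item $\cF\otimes_{\cO[\Delta]}\cO$ is the complex attached to $R\Gamma(\Delta,C)$;
\item $\cF\otimes_\cE\cP(U,\lambda)$ is dual to $R\Gamma(U,C\otimes\cV_\lambda)$;
\item $\cF\otimes_{\cE_v}\cP_v^\ord$ corresponds, under the equivalence at the other places, to the ordinary part of $R\Gamma(N(\cO_{F_v}),C)$.
\end{enumerate}
\end{Pro}
\begin{proof}
We claim that $\Ext^i(\tau,J)=0$ for $i>0$ in the category of all smooth representations, if $\tau$ is locally admissible and $J$ is injective in the block. By d\'evissage we may work over $k$ and take $\tau=\bigotimes\tau_v$ irreducible. For one factor and a fixed central character the claim is in \cite[\S5.4]{Pa2}. The general case follows from the Hochschild--Serre sequences for the centre and for the factors. Indeed, $J$ is acyclic for the centre, and $\mathrm{Hom}_{G_v}(\tau_v,J)$ is injective in the block of the remaining factors.

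The claim extends to $G_p\times\Delta$ by coinduction. It implies that $C$ is represented by a complex of injectives of the block, uniquely and functorially up to homotopy. This gives $\cF$, and (i) is clear. Admissible representations have socles of finite length, so the homology of $\cF$ is finitely generated. Injectives of the block are injective for compact open subgroups \cite{EP}, which gives (ii) and (iii).

Finally, $G_p$ acts on its extended building with compact stabilizers, and these have no $p$-torsion because $p\geq5$. So its smooth $\Ext$-groups vanish in large degree, and by the claim so do those of $\cE$.
\end{proof}

\section{Completed cohomology}\label{Global}
Fix a tame level $K^p$, a place $v\mid p$ and an integer $m\geq1$. Put
$$\widetilde H^i=\varinjlim_UH^i(X_{K^pU},\cO/\varpi^m)_\m,\qquad\widetilde H^i_{v}=\Big(\varinjlim_{U\supseteq N(\cO_{F_v})}H^i(X_{K^pU},\cO/\varpi^m)_\m\Big)^{\ord},$$
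where $U\subseteq G_p$ is compact open and the ordinary part is taken at $v$ only. The action of $T(F_v)$ on $\widetilde H^i_v$ defines a pair $(\xi_1,\xi_2)$ of operator-valued characters of $\Gal_v$. This section proves the following.

\begin{Thm}\label{LG}\leavevmode
\begin{enumerate}[(i)]
\item On $\widetilde H^i$ we have $t_v(\gamma)=\tr\rho_\m(\gamma)$ for all $\gamma\in\Gal_v$.
\item On $\widetilde H^i_v$ we have $(\rho_\m(g)-\xi_1(g))(\rho_\m(h)-\xi_2(h))=0$ for all $g,h\in\Gal_v$.
\end{enumerate}
\end{Thm}

\subsection{A twist}\label{Twist}
Let $H_0$ be one of the modules in the theorem and $\varphi\in\Gal_v$ a Frobenius lift. By admissibility only finitely many blocks and residual characters occur in $H_0$. Let $\Phi_1$ be the set of eigenvalues of $\varphi$ on $\bar\rho$, on the $\bar r$ that index $G_v$-blocks of $H_0$, and on the residual characters $\bar\xi_j$ of $H_0$. Let $\Phi_2$ be the set of its eigenvalues on $\bar\rho^{c,\vee}\epsilon^{-3}$ and on $\bar r^\vee\epsilon^{-3}$ for the $G_{v^c}$-blocks $\bar r$ of $H_0$.

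Let $\ell$ be a decomposed generic prime for $\bar\rho$ and $\zeta$ a root of unity of large prime order. By Grunwald--Wang there is a character $\psi$ of $\Gal_F$ of that order, unramified with Frobenius value $\zeta$ at all places above $p\ell$. Pull back to a tame level of index prime to $p$ and multiply by $\psi\circ\det$. This embeds the twist of $H_0$ in the cohomology attached to $\bar\rho\otimes\psi$. It multiplies $\Phi_1$ by $\zeta$ and $\Phi_2$ by $\zeta^{-1}$.

It therefore suffices to prove the identities on a submodule $H_0$ with $\Phi_1\cap\Phi_2=\emptyset$, assuming that $\bar\rho\oplus\bar\rho^{c,\vee}\epsilon^{-3}$ is decomposed generic. Let $e\in\cO[[\varphi^{\widehat\Z}]]$ be the idempotent that projects onto the residual eigenvalues in $\Phi_1$.

\subsection{The unitary group}
Let $\widetilde X$ denote the locally symmetric spaces of the quasi-split group $\mathrm U(2,2)$ over $F^+$. They have complex dimension $d=4f$. At the place $\bar v$ below $v$ the group is $\GL_4(\Q_p)$. The Levi factor of the Siegel parabolic $P$ is $\GL_2/F$. At $\bar v$ its lower block is $G_v$, and its upper block is $G_{v^c}$ via the inverse transpose.

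Let $\tilde\m$ be the pullback of $\m$ under the unnormalized Satake map. For a split place $w$ this map sends the first Hecke operator $\widetilde T_w$ to the trace of $\mathrm{Frob}_w$ on $\rho_\m\oplus\rho_\m^{c,\vee}\epsilon^{-3}$. We use the following facts.
\begin{enumerate}[(U1)]
\item For finite coefficients, $H^j(\widetilde X)_{\tilde\m}=0$ if $j<d$ and $H^j_c(\widetilde X)_{\tilde\m}=0$ if $j>d$ \cite[Theorem 1.1]{CS}.
\item Restriction from the Borel--Serre boundary to its Siegel stratum is an isomorphism on cohomology localized at $\tilde\m$ \cite[Theorem 2.4.2]{ACC}.
\item A cohomological cuspidal $\tilde\pi$ has a four-dimensional Galois representation $\tilde\rho$. It is de Rham at $v$ with the expected distinct weights, and $\WD(\tilde\rho|_{\Gal_v})^{ss}=\rec(\tilde\pi_{\bar v})^{ss}$ \cite[Theorem 2.3.3]{ACC}.
\item For a regular highest weight, interior cohomology is cuspidal \cite{Sch}.
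\end{enumerate}

Let $Q=LN_Q\subset\GL_4$ be the standard parabolic of type $(2,2)$ in case (i) and of type $(2,1,1)$ in case (ii). For a neat level $K'$ away from $\bar v$ and a finite smooth $\cO[K']$-module $V$ put
$$\cH^j(K',V)=\Big(\varinjlim_{K_{\bar v}\supseteq N_Q(\Z_p)}H^j(\widetilde X_{K'K_{\bar v}},V)_{\tilde\m}\Big)^{Q\text{-}\ord},$$
and define $\cH^j_c$ likewise. These are admissible representations of $L(\Q_p)$ (see \cite[\S2.2]{CN}). They carry the Hecke operators outside a finite set of places, which we allow ourselves to enlarge.

In case (i) let $t'$ and $t''$ be the operators $t$ of the two blocks of $L$. In case (ii) let $\xi_1'\epsilon^2$ and $\xi_2'\epsilon^3$ be the characters through which the last two blocks act.

\begin{Def}
An admissible representation $H$ of $L(\Q_p)$ with a commuting Hecke action is \emph{compatible} if there is a continuous class function $\Theta$ from $\Gal_F$ to the closure of the Hecke algebra in $\End(H)$ such that $\Theta(\mathrm{Frob}_w)=\widetilde T_w$ for almost all split $w$, and
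\begin{align}
&\Theta(g)=t'(g)+\epsilon(g)^{-2}t''(g)&&\text{in case (i)},\label{rel1}\\
&\xi_1'(e)\,\xi_2'(e)\,\Theta\big(\sigma e(g-\xi'_1(g))(h-\xi'_2(h))\big)=0&&\text{in case (ii)}\label{rel2}
\end{align}
for all $g,h\in\Gal_v$ and $\sigma\in\Gal_F$. Here all functions are extended linearly and continuously.
\end{Def}
Compatibility passes to subquotients and, by Chebotarev's theorem, to finite direct sums.

\subsection{Interior cohomology}
\begin{Pro}\label{interior}
The image of $\cH^d_c(K',\cO/\varpi^m)\to\cH^d(K',\cO/\varpi^m)$ is compatible.
\end{Pro}
\begin{proof}
Fix a lattice $\cV'$ of regular highest weight at the $p$-adic places other than $\bar v$. By (U1), shrinking $K'$ is injective on $\cH^d$. So we may assume that $\cV'/\varpi^m$ is constant and use it as coefficient system. Again by (U1), the module $\widehat\cH=\varprojlim_n\cH^d(K',\cV'/\varpi^n)$ is torsion-free, and it is $\Ord_Q$ of the degree $d$ cohomology completed at $\bar v$.

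Let $B\subseteq\widehat\cH[1/p]$ be the span of the spaces $\Ord_Q(\tilde\pi_{\bar v}\otimes V_\lambda^\vee)$. Here $\lambda$ is a regular weight of $\GL_4$, and $\tilde\pi$ is cuspidal and has an ordinary vector fixed by the parahoric subgroup of type $Q$.

\emph{Step 1: the image is contained in the reduction of $B\cap\widehat\cH$.}
Put $L_0=L(\Z_p)$ and $\sigma_\lambda=(V_\lambda)_{N_Q}$. The matrix coefficients of the $\sigma_\lambda$ span a dense subspace of $C(L_0,E)$. To see this, let $\nu$ be a measure that kills them. Any irreducible algebraic representation of $L$ that is non-trivial on each $\mathrm{SL}_2$-factor becomes some $\sigma_\lambda$ after a twist which is $p$-adically as close to $1$ as we like. So $\nu$ kills its coefficients. Choose a unipotent element $u_j\neq1$ in each $\mathrm{SL}_2$-factor of $L_0$. Then $\prod_j(u_j-1)\nu$ kills all polynomials and is zero. The $u_j-1$ are not zero divisors, so $\nu=0$.

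Consequently, for each finite quotient $\overline L$ of $L_0$ there is an $L_0$-stable lattice $W\subset C(L_0,\cO)$ in a finite sum of $\sigma_\lambda$'s which reduces onto $C(\overline L,\cO/\varpi^m)$. Write $\cH^d_c(W)$ for compactly supported ordinary cohomology with the additional coefficient system $W$. By (U1) this functor is right exact. So each element of $\cH^d_c(K',\cV'/\varpi^m)$ comes from some $\cH^d_c(W)$. Its image in $\cH^d$ then lifts to the image of $\cH_c^d(W)\to\widehat\cH$.

By Hida's independence of weight \cite[\S2.2]{CN}, ordinary cohomology with coefficients $\sigma_\lambda$ is the ordinary part of cohomology of parahoric level with coefficients $V_\lambda$. By (U4) the image of $\cH_c^d(W)\to\widehat\cH$ therefore lies in $B$.

\emph{Step 2: the relations hold on $B$.}
The closed Hecke algebra of $B$ is compact and embeds in $\prod_{\tilde\pi}\overline\Z_p$. By Chebotarev's theorem $\Theta=(\tr\tilde\rho)_{\tilde\pi}$ takes values in it. It remains to check \eqref{rel1} or \eqref{rel2} for a single $\tilde\pi$.

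We have $\Ord_Q(\tilde\pi_{\bar v}\otimes V_\lambda^\vee)=\tau\otimes\sigma_\lambda^\vee$, where $\tau$ is a direct summand of the Jacquet module twisted by $\delta_Q^{-1}$. A constituent of $\tau$ distributes the four Frobenius slopes of $\tilde\rho|_{\Gal_v}$ among the blocks of $L$. The Hodge--Tate weights are distributed in increasing order. Since the centre of $L$ acts unitarily, slopes and weights have the same sum in each block.

By weak admissibility the slopes then increase strictly from block to block, and the slope filtration comes from a filtration of $\tilde\rho|_{\Gal_v}$. In particular all constituents of $\tau$ have the same cuspidal support, and the supports of different blocks are disjoint. By the geometric lemma $\tau$ is irreducible.

In case (i) write $\tau=\tau'\otimes\tau''$. The filtration has subrepresentation $r'$ and quotient $r''\epsilon^{-2}$, where $r'$ and $r''$ have the weights and semisimplified Weil--Deligne parameters of the two factors of $\tau\otimes\sigma_\lambda^\vee$. Both $\tau'$ and $\tau''$ are unramified. Neither is a character, because a twist of an irreducible algebraic representation of dimension greater than one has no invariant norm. So they are irreducible principal series, and $r'$ and $r''$ are crystalline. Theorem \ref{pLL}(v) gives \eqref{rel1}.

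In case (ii) the graded pieces are, in order, a two-dimensional $r'$, then $\xi'_1$, then $\xi'_2$. Thus $(g-\xi_1'(g))(h-\xi_2'(h))$ has image in $r'$. Exactly two residual eigenvalues of $\tilde\rho(\varphi)$ lie in $\Phi_1$. So $e$ kills $r'$ if $\xi'_1(e)=\xi'_2(e)=1$. This gives \eqref{rel2}.
\end{proof}

\subsection{Degree shifting}
\begin{Lem}\label{boundary}
Fix $K_{\bar v}$. Every class of degree $j\geq d$ in the $\tilde\m$-localized boundary cohomology with finite coefficients dies after shrinking $K'$.
\end{Lem}
\begin{proof}
By (U2) it suffices to show that $\varinjlim H^j(\Gamma,k)=0$, where $\Gamma$ runs through the congruence subgroups of $P(F^+)$ with a fixed level at $\bar v$. Filter $\Gamma$ by the unipotent radical and the centre of the Levi factor.
\begin{itemize}
\item The unipotent part is a lattice. In the limit only its component at $\bar v$ contributes, so its cohomology lies in degrees at most $4$.
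\item The central part has finite index in $\cO_F^\times$. By Chevalley's theorem \cite{Che}, its subgroup of $p$-th powers contains a congruence subgroup of level prime to $p$. So its higher cohomology dies in the limit.
\item The quotient is a torsion-free non-uniform lattice in $\mathrm{PGL}_2(\mathbb C)^f$, of cohomological dimension at most $3f-1$.
\end{itemize}
The limit therefore vanishes for $j>3f+3$. Since $f\geq4$, we have $d>3f+3$.
\end{proof}

\begin{Pro}\label{shift}
For $j\geq d$, every submodule $H\subseteq\cH^j(K',V)$ that is finitely generated under $L(\Q_p)$ and the Hecke operators is compatible.
\end{Pro}
\begin{proof}
Hecke orbits are finite, so $H$ stays finitely generated when we omit finitely many places. By Lemma \ref{boundary} there is an open normal subgroup $K''\subseteq K'$, acting trivially on $V$, such that $H$ restricts to zero on the boundary at level $K''$.

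If $j=d$, then $H$ embeds in the image of $\cH^d_c(K'',V)\to\cH^d(K'',V)$, and Proposition \ref{interior} applies. If $j>d$, then $H$ dies at level $K''$ by (U1). So it lies in the image of the connecting map from $\cH^{j-1}(K',(\mathrm{Ind}_{K''}^{K'}V)/V)$. We conclude by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LG}]
Let $K$ be a level for $\GL_2$ which is sufficiently small at the $p$-adic places away from $\bar v$. Choose a level for $\mathrm U(2,2)$ whose intersection with $P$ is the semidirect product of $K$ and a unipotent group. A union of components of the Siegel stratum is then a bundle of $d$-dimensional tori over $X_K$ with a section. Integration along the fibres is surjective, since the Gysin map of the section splits it. With (U1) and (U2) we get a surjection
$$H^{d+i}(\widetilde X,\cO/\varpi^m)_{\tilde\m}\longrightarrow H^i(X_K,\cO/\varpi^m)_\m .$$
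It is equivariant for the Satake map. In the limit it is equivariant at $\bar v$ once the target is twisted by the character of the top cohomology of the unipotent radical. This character is $(\epsilon\circ\det)^{-2}\otimes(\epsilon\circ\det)^2$ (see \cite[II, \S3]{Em1}; the same shift by $d$ is used in \cite{CGH}).

Take $Q$-ordinary parts. By Proposition \ref{shift} every element of $H_0$ generates a compatible module. On it $\Theta$ is the trace of $\rho_\m\oplus\rho_\m^{c,\vee}\epsilon^{-3}$, and we have
$$t''=\epsilon^2t_v,\qquad t'(g)=\epsilon(g)^{-3}t_{v^c}(g^{-1}),\qquad\xi_j'=\xi_j .$$
The idempotent $e$ equals $1$ in the Cayley--Hamilton algebras of $\rho_\m$ and $t_v$. It equals $0$ in those of $\rho_\m^{c,\vee}\epsilon^{-3}$ and $t'$. Evaluating \eqref{rel1} at $e\gamma$ gives (i). In case (ii) we have $\xi_j(e)=1$. So \eqref{rel2} says that the matrix in question is orthogonal to all $\rho_\m(\sigma)$ under the trace pairing. These span the matrix algebra, which proves (ii).
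\end{proof}

\section{Patching}\label{Patching}
We now show that a single automorphic point, of any weight, forces patched completed homology to have full support. We work under the hypotheses of \cite[\S6.5]{ACC} away from $p$.

\begin{Hyp}[TW]
We have $\bar\rho=\bar\rho_\pi$ for a cuspidal $\pi$ of weight $\mu$, and $\bar\rho(\Gal_{F(\zeta_p)})$ is enormous. There is a finite set of places $S=\{v\mid p\}\sqcup S_u\sqcup S_a$ such that:
\begin{itemize}
\item every rational prime that lies below $S$ or ramifies in $F$ splits in an imaginary quadratic subfield of $F$;
\item $\pi$ is unramified outside $p$ and $S_u$;
\item for $w\in S_u$, $\pi_w$ has an Iwahori-fixed vector, $q_w\equiv1\bmod p$, and $\bar\rho$ is trivial on $\Gal_{F_w}$;
\item $S_a$ consists of two absolutely unramified places $w$ with $H^2(F_w,\mathrm{ad}\,\bar\rho)=0$, whose residue characteristics are odd, distinct, and not below $S_u$.
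\end{itemize}
\end{Hyp}
Let $K^p$ be Iwahori at $S_u$, pro-$w$ Iwahori at $w\in S_a$, and maximal elsewhere.

\subsection{The patched complex}
Let $\chi=(\chi_{w,1},\chi_{w,2})_{w\in S_u}$ be characters of $k(w)^\times$ that are trivial modulo $\varpi$. We consider two choices: $\chi=1$, and one with $\chi_{w,1}\neq\chi_{w,2}$ for all $w$. Let $R_\chi$ classify the deformations of $\bar\rho$ that are unramified outside $S$ and whose characteristic polynomial on inertia at $w\in S_u$ is that of $\chi_{w,1}\oplus\chi_{w,2}$. There is no condition at $p$ and none on the determinant.

By \cite[\S6.2]{ACC} there are an integer $q$ and Taylor--Wiles sets $Q_n$, $n\geq1$, of size $q$ with the following properties. The group $\Delta_n$ of diamond operators is a product of $2q$ cyclic groups of order at least $p^n$. The framed deformation ring $R_{\chi,n}^\square$ of level $Q_n$ is a quotient of a power series ring $R^\chi_\infty$ in $2q-4f$ variables over the completed tensor product of the local framed rings at $S$.

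Let $S_\infty$ be the power series ring over $\cO[[\Z_p^{2q}]]$ in the $4|S|-1$ framing variables, with augmentation ideal $\mathfrak a$. Then
\begin{equation}\label{numerics}
\dim R^\chi_\infty[1/p]=4|S|+2q+4f,\qquad\dim S_\infty[1/p]=4|S|+2q-1 .
\end{equation}
Taylor's results on the local rings at $S_u$ (see \cite[\S6.2]{ACC}), together with \cite{BIP}, give the following.
\begin{enumerate}[(R1)]
\item The two rings $R_\infty^\chi$ are equidimensional, their generic points have characteristic zero, and they agree modulo $\varpi$.
\item For $\chi\neq1$ the spectrum of $R_\infty^\chi$ is irreducible. In $R^1_\infty$ every prime minimal over $\varpi$ contains a unique minimal prime.
\end{enumerate}

At $v\mid p$ we take the block of $(\bar\rho|_{\Gal_v})^{ss}$. The traces of the universal local liftings $\rho_v$ make $R^\chi_\infty$ a $Z$-algebra.

Let $C_n$ be the completed cochain complex of Taylor--Wiles level $Q_n$ with coefficients $(E/\cO)(\chi^{-1})$, localized as in \cite[\S6.5]{ACC}. Let $C_0$ be the one of level $K^p$. Then $R\Gamma(\Delta_n,C_n)\simeq C_0$. By Theorem \ref{LG}(i) the cohomology lies in our block. So Proposition \ref{complex} gives minimal complexes $\cF^\chi_n$ with $\cF^\chi_n\otimes_{\cO[\Delta_n]}\cO\cong\cF^\chi_0$. They are bounded, because $\cF_0^\chi$ is.

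Let $\T_n$ be the $Z[\Delta_n]$-algebra generated by the spherical Hecke operators inside the homotopy endomorphisms of $\cF_n^\chi$. There is a surjection of $Z[\Delta_n]$-algebras
\begin{equation}\label{RtoT}
R_{\chi,n}\longrightarrow\T_n/I_n,
\end{equation}
where $I_n$ is nilpotent of exponent bounded independently of $n$. Indeed, on cohomology the conditions away from $p$ hold up to bounded nilpotence at every level at $p$, by \cite[Theorem 3.1.1 and \S6.5]{ACC}. The $Z$-linearity is Theorem \ref{LG}(i), extended to $\chi\neq1$ by the Hochschild--Serre sequence. Finally, an ideal that kills the homology of a complex of bounded length is nilpotent of bounded exponent in the derived category.

\begin{Pro}\label{patch}
There are a power series ring $A$ over $Z\hot S_\infty$, bounded complexes $\cF^\chi_\infty$ of finite projective right $\cE\hot S_\infty$-modules on which $A$ acts up to homotopy, and surjections of $Z$-algebras $A\to R^\chi_\infty\to R_\chi$, with the following properties.
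\begin{enumerate}[(i)]
\item The kernel of $A\to R^\chi_\infty$ acts nilpotently.
\item Any lift to $A\otimes_{Z_v}\Lambda_v$ of an entry of $(\rho_v(g)-\xi_1(g))(\rho_v(h)-\xi_2(h))$ acts nilpotently, up to homotopy, on $\cF^\chi_\infty\otimes_{\cE_v}\cP_v^\ord$.
\item We have $\cF^\chi_\infty/\mathfrak a\cong\cF^\chi_0$, and $\mathfrak a$ maps to zero in $R_\chi$. On $\cF_0^\chi$ the ring $A$ acts through a map $A\to\T_0$ that lifts $A\to R_\chi\to\T_0/I_0$.
\item Modulo $\varpi$ the two complexes are isomorphic and the two maps $A\to R_\infty^\chi/\varpi$ agree. There the two actions of $A$ commute and agree modulo a nilpotent ideal.
\end{enumerate}
\end{Pro}
\begin{proof}
Put $A=(Z\hot S_\infty)[[Y_1,\dots,Y_a]]$, and send the $Y_j$ to fixed generators of the maximal ideal of $R_\infty^\chi$. For each $n$, adjoin the framing variables to $\cF_n^\chi$ and $\T_n$. Lift $S_\infty\to R^\square_{\chi,n}$ to $R_\infty^\chi$. Lift the images of the $Y_j$ under \eqref{RtoT} to the framed Hecke algebra. This gives a surjection $A\to R^\chi_\infty$ and an action of $A$ on the framed complex.

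These data satisfy (i)--(iii) with exponents independent of $n$. For (ii) we use Theorem \ref{LG}(ii), Proposition \ref{complex}(iii), and the same reasoning as for \eqref{RtoT}. We make the Galois-theoretic choices for the deformation problem with no condition at $S_u$ and use them for both $\chi$. Then (iv) holds as well, because the two coefficient systems agree modulo $\varpi$.

By minimality, the graded module underlying the framed complex is the base change of $\cF_0^\chi$. Modulo an open ideal $\mathfrak b$ of $Z\hot S_\infty$ there are thus only finitely many possibilities for the differentials, the chain maps representing the $Y_j$, and the isomorphisms in (iii) and (iv). The same holds for the ring maps modulo powers of the maximal ideals. Pass to a subsequence along which all these converge, and take the limit.

By compactness, a chain map is null-homotopic if it is so modulo every $\mathfrak b$. Modulo $\mathfrak b$ the limit agrees with the data at some level $n$, and $A$ acts through a finite quotient. So (i)--(iv) persist.
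\end{proof}

The groups $H_i(\cF^\chi_\infty)$ are finite $A$-modules supported on $\Spec R^\chi_\infty$. For a minimal prime $\mathfrak c$ of $R^\chi_\infty$ we define
$$\rk(\mathfrak c)=\sum_i(-1)^i\len_{A_{\mathfrak c}}H_i(\cF^\chi_\infty)_{\mathfrak c}.$$
We drop $\chi$ from the notation when $\chi=1$.

\subsection{Leaving the weight of $\pi$}
\begin{Pro}\label{seed}
There is a minimal prime $\mathfrak c$ of $R_\infty$ with $\rk(\mathfrak c)\neq0$.
\end{Pro}
\begin{proof}
Let $\Sigma$ be the set of $v\mid p$ at which $\rho_\pi$ is reducible. For $v\in\Sigma$, fact (G2) and the genericity of $\pi_v$ show that $\Ord(\pi_v\otimes V_{\mu_v}^\vee)\neq0$. For $v\notin\Sigma$ choose $U_v$ with $\pi_v^{U_v}\neq0$. Put
$$\cN_v=\begin{cases}\cP_v^\ord&v\in\Sigma,\\ \cP_v(U_v,\mu_v)&v\notin\Sigma,\end{cases}\qquad\cN=\widehat{\bigotimes_v}\,\cN_v,\qquad D=\cF_\infty\otimes_\cE\cN .$$
Let $A'$ be the finite $A$-algebra obtained by tensoring with $\Lambda_v$ over $Z_v$ for all $v\in\Sigma$. It acts on $D$. Let $W\subseteq\Spec R_\infty[1/p]$ be the preimage of the support of $\cN$ in $\Spec Z$. The support of $H_*(D)[1/p]$ lies over $W$.

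\emph{Step 1: the family through $\pi$.}
Let $T'$ be a small open pro-$p$ subgroup of $\prod_{v\in\Sigma}T(\Z_p)$, and put $S'=S_\infty[[T']]$. The terms of $D$ are pro-free over $S'$. Specialize $D$ at $\mathfrak a$ and at the algebraic character of $T'$ given by $\mu$. By Proposition \ref{complex} and Hida's control theorem, the result is dual to the $\Sigma$-ordinary part of a complex $R\Gamma(X_{K^pU},\cV_\mu\otimes E/\cO)_\m$. So $D$ is perfect over $S'$. By (G1) the rational homology of this specialization lies in degrees $[f,3f-1]$, and $\pi$ contributes to it. Let $x'_\pi\in\Spec A'[1/p]$ be the resulting point, and $x_\pi\in W$ its image.

By Lemma \ref{dims} and \eqref{numerics}, the dimension of $W$ at $x_\pi$ is at most
\begin{equation}\label{bound}
\dim R_\infty[1/p]-|\Sigma|-3(2f-|\Sigma|)=\dim S'[1/p]-(2f-1).
\end{equation}
We use \cite[Lemma 6.2]{CG}: over a regular local ring, the homology of a non-acyclic complex of finite free modules of length $l$ has codimension at most $l$, and in case of equality it lies in a single degree. Complete $S'[1/p]$ at the point below $x'_\pi$ and apply this to the summand of $D$ at $x_\pi'$, with $l=2f-1$. It follows that $H_*(D)_{x_\pi'}$ lies in a single degree, and that its support has a component of dimension \eqref{bound}. Let $\eta'$ be the generic point of this component. Its image $\eta$ is a generic point of $W$.

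\emph{Step 2: an Euler characteristic.}
Consider the open part of $W$ where $\rho_v$ is irreducible for all $v\notin\Sigma$. In it, the points at which some $\rho_v$ is not good have dimension less than \eqref{bound}, by Lemma \ref{dims}. So $\eta$ specializes to a closed point $x\in W$ at which every $\rho_v$ is good.

In particular, for $v\in\Sigma$ the representation $\rho_v$ at $\eta$ has distinct characters and a unique stable line. At any point of the support of $H_*(D)$ above $\eta$, Proposition \ref{patch}(ii) forces $\xi_1$ to be the character of that line. So $\eta'$ is the only such point. Hence $H_*(D)_\eta$ is non-zero, of finite length, and concentrated in one degree. The $\Tor$ spectral sequence gives
\begin{equation}\label{euler}
\sum_{i,j}(-1)^{i+j}\len\Tor_j^\cE(H_i(\cF_\infty),\cN)_\eta\neq0 .
\end{equation}
All the lengths are finite, because $\eta$ is a generic point of $W$.

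\emph{Step 3: passing to the centre.}
We may assume that $x$ is $E$-rational. Complete everything at $x$ and denote this by a hat. Let $m_i$ be the completion of $H_i(\cF_\infty)$, and let $\hat\eta$ be a prime of $\widehat A$ minimal over $\eta$. By flatness, \eqref{euler} remains true after completion. Consider the $\widehat Z$-module
$$\cN'=\widehat{\bigotimes_{v\in\Sigma}}\widehat Z_v/s_v\ \hot\ \widehat{\bigotimes_{v\notin\Sigma}}\widehat\cN_v .$$
By Lemma \ref{order}, the $\widehat\cE$-module $\widehat\cE\otimes_{\widehat Z}\cN'$ has a filtration whose graded module is a non-zero direct sum of copies of $\widehat\cN$. Since $\widehat\cE$ is free over $\widehat Z$, we obtain
\begin{equation}\label{euler2}
\sum_{i,j}(-1)^{i+j}\len\Tor_j^{\widehat Z}(m_i,\cN')_{\hat\eta}\neq0 .
\end{equation}

\emph{Step 4: multiplicities.}
By Lemma \ref{order} the ring $\widehat Z$ is regular and $\widehat R_\infty$ is flat over it. Let $\mathfrak q\subset\widehat Z$ be the prime below $\hat\eta$. By going down, $\mathfrak q$ is minimal in the support of $\cN'$. Also $\hat\eta$ is minimal over $\mathfrak q\widehat R_\infty$. So a regular system of parameters $\underline z$ of $\widehat Z_{\mathfrak q}$ is a system of parameters of $(\widehat R_\infty)_{\hat\eta}$.

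The module $\cN'_{\mathfrak q}$ has finite length, and the Koszul complex of $\underline z$ resolves the residue field. The Euler characteristic of Koszul homology is the multiplicity $e(\underline z;-)$. So the left side of \eqref{euler2} is $\len\cN'_{\mathfrak q}$ times
$$\sum_i(-1)^ie(\underline z;m_{i,\hat\eta})=\sum_{\hat{\mathfrak c}\subseteq\hat\eta}e\big(\underline z;(\widehat R_\infty/\hat{\mathfrak c})_{\hat\eta}\big)\sum_i(-1)^i\len m_{i,\hat{\mathfrak c}},$$
where $\hat{\mathfrak c}$ runs over minimal primes of $\widehat R_\infty$. One of the inner sums is therefore non-zero. It is a positive multiple of $\rk(\mathfrak c)$ for the minimal prime $\mathfrak c$ below $\hat{\mathfrak c}$.
\end{proof}

\subsection{Full support}
\begin{Thm}\label{support}
The support of $H_*(\cF_\infty)$ is all of $\Spec R_\infty$.
\end{Thm}
\begin{proof}
Let $\mathfrak P$ be a minimal prime of $R_\infty/\varpi$, and put
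$$n(\mathfrak P)=\sum_i(-1)^i\len H_i(\cF^\chi_\infty/\varpi)_{\mathfrak P}.$$
By Proposition \ref{patch}(iv) this does not depend on $\chi$. For either $\chi$, the ring $(R_\infty^\chi)_{\mathfrak P}$ has dimension one and a unique minimal prime $\mathfrak c$. For a finite $A_{\mathfrak P}$-module $M$ supported on its spectrum we have
$$\len M/\varpi-\len M[\varpi]=\len M_{\mathfrak c}\cdot\len\,(R^\chi_\infty/(\mathfrak c,\varpi))_{\mathfrak P}.$$
So $n(\mathfrak P)$ is a positive multiple of $\rk(\mathfrak c)$. By (R1) every minimal prime lies in some $\mathfrak P$.

By Proposition \ref{seed} some $n(\mathfrak P)$ is non-zero. Hence the unique minimal prime for $\chi\neq1$ has non-zero rank. Hence all $n(\mathfrak P)$ are non-zero, and so $\rk(\mathfrak c)\neq0$ for every minimal prime $\mathfrak c$ of $R_\infty$.
\end{proof}

\begin{Rem}
By Proposition \ref{patch}(iii) and Nakayama's lemma, the map $R_1\to\T_0/I_0$ has nilpotent kernel. Thus every deformation classified by $R_1$, de Rham or not, occurs in completed homology.
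\end{Rem}

\section{Applications}\label{Applications}
\subsection{Classicality}
We keep the hypotheses (CM) and (TW).

\begin{Pro}\label{classical}
Let $x\colon R_\infty\to\cO$ be a point such that $\rho_{x,v}$ has weight $\lambda_v$ for every $v\mid p$. Then $x$ lies in the support of $H_*(\cF_\infty\otimes_\cE\cP(U,\lambda))$ for some $U$.
\end{Pro}
\begin{proof}
If $\rho_{x,v}$ is irreducible, choose $U_v$ with $(\Pi(\rho_{x,v})\otimes V_{\lambda_v})^{U_v}\neq0$, using Theorem \ref{pLL}(iv).

If it is reducible, call its characters $\alpha_v$ and $\beta_v$, where $\alpha_v$ has the smaller Hodge--Tate weight. Then $H^1_g(\beta_v/\alpha_v)=0$, so $\alpha_v$ is a subrepresentation. The representation $I(\beta_v,\alpha_v)$ is irreducible, because the weights exclude $\beta_v=\alpha_v\epsilon$. The representation $I(\alpha_v,\beta_v)$ contains the tensor product of $V_{\lambda_v}^\vee$ with a smooth principal series. If it is reducible, both the character and the Steinberg constituent have locally algebraic vectors of this weight. So we may choose $U_v$ with $(\Pi\otimes V_{\lambda_v})^{U_v}\neq0$ for every constituent $\Pi$ of $I(\alpha_v,\beta_v)$.

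The group $U=\prod U_v$ depends only on the traces of the $\rho_{x,v}$.

\emph{Suppose first that no $\rho_{x,v}$ is split.} By Theorem \ref{support} there is a least $i$ with $H_i(\cF_\infty)_x\neq0$. After localizing at $x$, homology in degree $i$ commutes with tensor products. The non-zero $\cE$-module $H_i(\cF_\infty)\otimes_{A,x}E$ has a simple quotient $m=\bigotimes m_v$. Let $\Pi_v$ correspond to $m_v$ as in Theorem \ref{pLL}(ii).

Assume that $\Pi_v=I(\beta_v,\alpha_v)$ for some $v$. Then $m\otimes_{\cE_v}\cP_v^\ord$ is a non-zero quotient of $H_i(\cF_\infty\otimes_{\cE_v}\cP_v^\ord)_x$ on which $\xi$ acts as $(\beta_v,\alpha_v)$. Proposition \ref{patch}(ii) gives
$$(\rho_{x,v}(g)-\beta_v(g))(\rho_{x,v}(h)-\alpha_v(h))=0 .$$
So $\beta_v$ is a subrepresentation too, and $\rho_{x,v}$ is split. This is a contradiction.

By the choice of $U$ we therefore have $m\otimes_\cE\cP(U,\lambda)\neq0$. This module is a quotient of $H_i(\cF_\infty\otimes_\cE\cP(U,\lambda))_x$, which proves the claim.

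\emph{In general,} replace each split $\rho_{x,v}$ by the extension of $\beta_v$ by $\alpha_v$ with cocycle $u\,c_v$. Here $u$ is a variable, and $c_v$ represents a non-zero class in $H^1(\alpha_v/\beta_v)$. Such a class exists by the Euler characteristic formula, and we scale it so that the resulting matrices are integral. Keep all other coordinates of $x$. This defines a map $R_\infty\to\cO[[u]]$ which is $x$ at $u=0$.

The first case applies, with the same $U$, at every non-zero $u\in\varpi\cO$. These points are Zariski dense in $\Spec\cO[[u]]$, and the support is closed. So it contains $x$.
\end{proof}

\begin{Cor}\label{special}
Every deformation $\rho$ classified by $R_1$ that is de Rham with distinct Hodge--Tate weights at all $v\mid p$ is automorphic.
\end{Cor}
\begin{proof}
Let $x\colon R_\infty\to R_1\to\cO$ be the corresponding point. It kills $\mathfrak a$. The complex $\cF_\infty\otimes_\cE\cP(U,\lambda)$ is flat over $S_\infty$, and by Proposition \ref{classical} it has homology at $x$. Apply Nakayama's lemma in the lowest such degree. It shows that $\cF_0\otimes_\cE\cP(U,\lambda)$ has homology at $x$. By Propositions \ref{complex}(ii) and \ref{patch}(iii), the eigensystem of $\rho$ occurs in $H^*(X_{K^pU},\cV_\lambda)_\m[1/p]$. Now apply (G1).
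\end{proof}

\subsection{The Fontaine--Mazur conjecture}\label{FM}
We now drop (CM) and (TW).

\begin{proof}[Proof of the Main Theorem]
We make the solvable base change of \cite[\S6.5]{ACC}, taking care that $p$ stays split. Choose a finite set $V$ of odd rational primes. It should contain $p$, a decomposed generic prime, and enough further primes that every Galois extension of $F$ split above $V$ is linearly disjoint from $\overline F^{\ker\bar\rho}(\zeta_p)$. We may assume that $F$, $\rho$ and $\pi$ are unramified above $V\setminus\{p\}$.

Choose a totally real solvable extension of $F^+$ of degree at least $4$, split above $V$, with the following property. Over its compositum with $F$, at each place $w\nmid p$ where $\rho$ or $\pi$ ramifies, $\rho$ is unipotently ramified, $\pi$ has an Iwahori-fixed vector, $\bar\rho$ is trivial and $q_w\equiv1\bmod p$. As in \emph{loc.~cit.}, adjoin three imaginary quadratic fields split at $V$, so that $p$, the primes below such $w$, and all ramified primes split in one of them. Call the result $F'$. Then $p$ splits completely in $F'$, and (b), (c) and (CM) hold over $F'$.

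The extension $F'(\zeta_p)/F'$ is cyclic of degree $p-1\geq4$. By Dickson's classification, the abelianization of the projective image of $\bar\rho$ has exponent at most $3$. So some $\sigma\in\Gal_{F'}\setminus\Gal_{F'(\zeta_p)}$ has scalar image. By Chebotarev's theorem there are infinitely many places $w$ of degree one with $\bar\rho(\mathrm{Frob}_w)$ scalar and $q_w\not\equiv1\bmod p$. For these $H^2(F'_w,\mathrm{ad}\,\bar\rho)=0$, and we take two of them as $S_a$.

Now (TW) holds, and $\rho|_{\Gal_{F'}}$ is automorphic by Corollary \ref{special}. It is irreducible, so $\rho$ is automorphic by solvable descent \cite[Proposition 6.5.13]{ACC}.
\end{proof}

The first consequence is a statement about Galois representations alone.

\begin{Cor}\label{symmetry}
Let $\rho$ be as in the Main Theorem, with Hodge--Tate weights $a_v<b_v$ at $v\mid p$. Then $a_v+b_{v^c}$ does not depend on $v$. In particular, a representation $\bar\rho$ satisfying (b) and (c) has no regular geometric lift with $b_v-a_v\neq b_{v^c}-a_{v^c}$ for some $v$.
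\end{Cor}
\begin{proof}
Apply Clozel's purity lemma \cite[Lemme 4.9]{Clo} to $\pi'$ and use (G2).
\end{proof}

In the second consequence no automorphy is assumed. The representation $\rho$ itself need not come from a totally real field.

\begin{Cor}
Let $F/\Q$ be a solvable Galois CM field, for instance an imaginary quadratic field, in which $p\geq5$ splits completely. Let $\rho$ be continuous, unramified almost everywhere, and satisfy (a) and (b). If a twist of $\bar\rho$ extends to an odd representation of $\Gal_\Q$, then $\rho$ is automorphic.
\end{Cor}
\begin{proof}
The extension is modular by \cite{KW}. Solvable base change and a twist of finite order give (c).
\end{proof}

\end{document}
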